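\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\bG}{\overline{G}}
\newcommand{\bW}{\overline{W}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\type}{\mathrm{type}}
\newcommand{\Tr}{\mathrm{Tr}}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
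\newtheorem{proposition}[definition]{Proposition}

\title{Birational Types in Basic Rapoport-Zink Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach an elliptic conjugacy class in a Weyl group to each irreducible component of a basic Rapoport-Zink space of hyperspecial level. The class determines the component up to stable birational equivalence and perfection. For odd $p$ it is an equivariant birational invariant. When the group of quasi-isogenies is quasi-split, the orbits of components lying above a regular class are counted by the invariants of a Vinberg subgroup of the Langlands dual group. This refines the count of Chen-Zhu and Xiao-Zhu. As an application, we compute the class of every component of the supersingular locus for $\GU(r,s)$ at an unramified prime.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

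\section{Introduction}

This paper studies the birational geometry of the irreducible components of basic Rapoport-Zink spaces, and relates it to the Langlands dual group. The results are then applied to unitary Shimura varieties of every signature.

Fox \cite{Fox} showed that the components of the supersingular $\GL_4$ Rapoport-Zink space are projective lines. At an inert prime, the components for $\GU(1,n-1)$ and $\GU(2,2)$ are compactifications of Deligne-Lusztig varieties attached to Coxeter elements \cite{VW,HP}. These cases belong to the short list of \cite{GHN}. For a general group the \emph{set} of components is known. Its orbits are counted by a weight multiplicity of the dual group, as conjectured by Chen and Zhu \cite{XZ,ZZ,Nie}, and the stabilizers are very special parahoric subgroups \cite{HZZ}. We ask which varieties occur as components, and how often.

Let $G$ be an unramified adjoint group over a $p$-adic field $F$ with residue field $\F_q$. Let $\mu$ be a minuscule coweight, and let $b$ be the basic class for which the affine Deligne-Lusztig variety $X=X_\mu(b)$ is nonempty. Let $J$ be the group of $F$-points of the $\sigma$-centralizer of $b$. After perfection, every connected component of a reduced basic Rapoport-Zink space of hyperspecial level is a connected component of such an $X$ \cite{Zhu,CKV}. All birational statements below concern perfections.

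The stabilizer in $J$ of an irreducible component $Z\subset X$ has a reductive quotient $\bG$, with Frobenius $\varphi$ and Weyl group $\bW$. A $\bW$-conjugacy class $\fc\subset \bW\varphi$ gives a maximal torus $T_\fc\subset\bG$. If $\fc$ is elliptic, it also gives the Deligne-Lusztig variety $\mathrm{DL}(\fc)$ of an element of minimal length in $\fc$. The Bruhat order induces a partial order $\preceq$ on elliptic classes, whose least element is the Coxeter class.

\begin{theoremA}
Every irreducible component $Z\subset X$ determines a set $I$ of simple reflections of $\bW$ with the following properties.
\begin{enumerate}
\item $Z$ is birational to the product of an affine space and the smooth projective variety
$$Y_I=\{gP_I\in \bG/P_I \ | \ g^{-1}\varphi(g)\in P_IP_{\varphi(I)}\}.$$
\item Among the elliptic classes meeting $\varphi W_I$ there is a greatest one, denoted $\type(Z)$. The component $Z$ is stably birational to $\mathrm{DL}(\type(Z))$.
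\item Let $q\geq 3$ and let $\fc$ be elliptic. Then $\fc\preceq\type(Z)$ if and only if $T_\fc(\F_q)$ has a fixed point on every proper equivariant birational model of $Z$. In particular, the type is an equivariant birational invariant.
\end{enumerate}
\end{theoremA}

(The set $I$ is defined in Section \ref{strata}. The group $T_\fc(\F_q)$ acts through a lift to the stabilizer of $Z$, which is unique up to conjugacy.)

Our main result counts components according to their type. Suppose that $J$ is quasi-split, so that we may take $b=1$ and $\bW\varphi=W\sigma$. Let $V_\mu$ be the representation of the dual group $\hG$ with highest weight $\mu$. The lifts of an elliptic class $\fc$ to $N(\widehat T)\sigma$ are all conjugate. Let $H_\fc\subset\hG$ be the centralizer of one of them. The class $\fc$ is \emph{regular} if its elements have an eigenvector lying on no root hyperplane \cite{Spr}.

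\begin{theoremB}
Assume that $b=1$. For an elliptic class $\fc\subset W\sigma$, let $N_\fc$ be the number of $J$-orbits of irreducible components $Z\subset X$ with $\type(Z)\succeq\fc$. Then
$$N_\fc\ \leq\ \dim V_\mu^{H_\fc},$$
and equality holds whenever $\fc$ is regular.
\end{theoremB}

For the Coxeter class, $H_\fc$ is a torus and every component is counted. This case is the theorem of Xiao and Zhu \cite{XZ}. For the other regular classes, the $H_\fc$ are groups from Vinberg's theory of graded Lie algebras \cite{Pan,RLYG}. For example, let $G$ be the restriction of scalars of an unramified unitary group in three variables, with signature $(2,1)$ at all $f$ embeddings. Then exactly $\dim((\C^3)^{\otimes f})^{\SO_3}$ orbits of components are stably rational, and all other components are stably birational to a Fermat curve.

The model for Theorem A(1) is the work of Fox-Imai \cite{FI} and Fox-Howard-Imai \cite{FHI} on $\GU(2,n-2)$. They fiber a dense open subset of each component over a Deligne-Lusztig variety, and \cite{FHI} does so without passing to perfections. Our strata are of the kind used in \cite{XZ,Nie}. The reduction method of \cite{DL,He14,HZZ} relates any component to \emph{some} Deligne-Lusztig variety, which is known to be a Coxeter variety in the cases of positive Coxeter type \cite{SSY}. Theorem A identifies this variety in general. The combinatorics used for this is that of He's cocenter of the $0$-Hecke algebra \cite{He15}.

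The inequality in Theorem B is a triangularity argument, in the style of \cite{FKK}. For the reverse inequality we intersect Satake cycles with the graph of Frobenius, an idea taken from \cite{XZ}. The new step is to reduce modulo a prime $\ell$ dividing the order of $T_\fc(\F_q)$. The characteristic numbers of a component then vanish unless its type is at least $\fc$, while the Lefschetz formula shows that they still detect all of $V_\mu^{H_\fc}$.

Finally, we make Theorem A explicit for the $\GU(r,s)$ Shimura variety, with $n=r+s\geq3$. At a split prime every component has Coxeter type (Section \ref{split}). For an inert prime, put $N=n$ if $rs$ is even and $N=n-1$ if $rs$ is odd. Consider a palindrome $\nu$ of length $N$ in the letters $0$ and $1$. Write the lengths of its maximal constant runs as $c_k,\dots,c_1,c_0,c_1,\dots,c_k$, and put $c_j=0$ for $j>k$. If $rs$ is even, call $\nu$ \emph{admissible} if it contains $r$ zeros. If $rs$ is odd, call $\nu$ admissible if $c_0=1$ and there are $r-1$ zeros away from the middle letter. Let $Y_\nu$ be the variety of flags in $\overline{\F}_p^N$ which have one subspace of dimension $i$ for each $i$ with $\nu_i\nu_{i+1}=10$, and whose members form a flag together with their orthogonal complements for the pairing $\sum x_iy_i^p$.

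\begin{theoremC}
Let $p$ be an odd inert prime, and let $\mathcal{M}^{ss}_K$ be the supersingular locus of the $\GU(r,s)$ Shimura variety, with $K_p$ hyperspecial and $K^p$ sufficiently small. Each irreducible component of $\mathcal{M}^{ss}_K$ is birational to the product of $Y_\nu$ and an affine space, for an admissible word $\nu$, and every admissible word occurs.

The component is stably birational to the Deligne-Lusztig variety of its type, for the group $\mathrm{U}_N$. This type is the partition $(n_1,n_2,\dots)$ of $N$ into $c_0$ odd parts such that, for all $h\geq1$,
\begin{equation}\label{formula}
\sum_i\min\Big(\frac{n_i-1}{2},h\Big)=\min\Big(hc_0,\ \min_{0\leq j<h}\big(c_1+\dots+c_j+(h-j)c_{j+1}\big)\Big).
\end{equation}
Every partition of $n$ into odd parts occurs for some signature.
\end{theoremC}

These results do not describe the boundaries of the components or their intersections. Equality in Theorem B can fail for classes that are not regular (Section \ref{examples}). For those, Section \ref{count} gives only a combinatorial formula for $N_\fc$.

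\subsection{Notation}

We allow $F$ to be any nonarchimedean local field, with uniformizer $t$, and assume that it is $p$-adic when $b\neq1$. Let $k=\overline{\F}_q$, and let $L$ be the completed maximal unramified extension of $F$. Fix $T\subset B\subset G$ over $\mathcal{O}_F$, with Weyl group $W$ and coweight lattice $X_*$. Let $\rho$ be half the sum of the positive roots, and put $\delta=\langle\rho,\mu\rangle$. We write $\Gr=G(L)/G(\mathcal{O}_L)$ and $\varphi=b\sigma$, so that
$$X=\{y\in\Gr \ | \ \inv(y,\varphi y)=\mu\}.$$
The map $\varphi$ acts on $G(L)$ by conjugation, with fixed group $J$. Schemes are perfect, except in Sections \ref{satake} and \ref{modl}.

\section{From the Rapoport-Zink Space to Deligne-Lusztig Varieties}\label{strata}

In this section we cut $X$ by the orbits of a parahoric subgroup. Each piece maps to one of the varieties $Y_I$, and the objective is to find the generic fiber for the pieces that are dense in a component.

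\subsection{Orbits of a Parahoric Subgroup}

Identify the apartment of $T$ with $X_*\otimes\R$, so that $\lambda\in X_*$ corresponds to $t^\lambda\in\Gr$. The root group of an affine root $a$ fixes $t^\lambda$ exactly when $a(\lambda)\geq0$. Take the base alcove in the dominant chamber, and choose $b$ to normalize $T$ and to preserve this alcove.

Fix a vertex $x$ of the building of $J$ in the closed base alcove. Thus $x$ is the only $\varphi$-fixed point in the affine span of its facet. Let $\cP\subset G(L)$ be the parahoric subgroup of $x$, with reductive quotient $\bG$ and Weyl group $\bW$. Let $C$ be the closed chamber of $\bW$ containing the base alcove. It is stable under $\varphi$, and $X_*\cap C$ indexes the $\cP$-orbits on $\Gr$. An element of $\bW\varphi$ is \emph{elliptic} if $x$ is its only fixed point in the apartment.

For $\lambda\in X_*\cap C$, let $\cP^\lambda$ be the stabilizer of $t^\lambda$ in $\cP$, and let $I(\lambda)$ be the set of simple reflections of $\bW$ fixing $\lambda$. The group $\cP^\lambda$ is generated by $T(\mathcal{O}_L)$ and the root groups with $a(x)\geq0$ and $a(\lambda)\geq0$. Its image in $\bG$ is the standard parabolic $P_{I(\lambda)}$. Put
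$$X_\lambda=X\cap\cP t^\lambda \quad\text{and}\quad \Lambda=\{\lambda\in X_*\cap C \ | \ \varphi\lambda-\lambda\in W\mu\}.$$

\begin{lemma}\label{pairs}
Let $\lambda\in X_*\cap C$.
\begin{enumerate}
\item The set of pairs in $\cP t^\lambda\times\cP t^{\varphi\lambda}$ in relative position $\mu$ is the $\cP$-orbit of $(t^\lambda,t^{\varphi\lambda})$ if $\lambda\in\Lambda$, and is empty otherwise.
\item If $\lambda\in\Lambda$, a class $\fc\subset\bW\varphi$ meets $\varphi W_{I(\lambda)}$ if and only if $w\lambda-\lambda\in W\mu$ for some $w\in\fc$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\mu$ is minuscule, two coweights whose difference lies in $W\mu$ belong to a common closed alcove. So one element of $\bW$ moves both into $C$. A pair in relative position $\mu$ is fixed by an Iwahori subgroup. By the Bruhat decomposition it is $\cP$-conjugate to a pair of such coweights, and (1) follows.

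For (2), suppose that $w\lambda-\lambda\in W\mu$, and let $u\in\bW$ move $\lambda$ and $w\lambda$ into $C$. Then $u\lambda=\lambda$ and $uw\lambda=\varphi\lambda$, so $uwu^{-1}\in\varphi W_{I(\lambda)}$. The converse is clear.
\end{proof}

\begin{definition}
An element $\lambda\in\Lambda$ is \emph{tight} if $I(\lambda)$ meets every $\varphi$-orbit of simple reflections of $\bW$. In this case $Z_\lambda$ denotes the closure of $X_\lambda$.
\end{definition}

Let $\lambda\in\Lambda$ and $I=I(\lambda)$. By Lang's theorem, $Y_I$ is smooth and projective, and $\bG(\F_q)$ permutes its connected components transitively. It is connected exactly when $\lambda$ is tight \cite{BR}. In that case $\varphi W_I$ contains a twisted Coxeter element, which is elliptic \cite{Spr}.

\begin{proposition}\label{fibration}
Let $\lambda\in\Lambda$, and let $n(\lambda)$ be the number of roots $\gamma$ with $\langle\gamma,\lambda-x\rangle<0<\langle\gamma,\varphi\lambda-x\rangle$. Then $X_\lambda$ has pure dimension $\delta-n(\lambda)/2$, and it maps $\cP^\varphi$-equivariantly onto $Y_{I(\lambda)}$. If $\lambda$ is tight, then $X_\lambda$ is irreducible and is birational to the product of $Y_{I(\lambda)}$ and an affine space.
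\end{proposition}

We will prove this by climbing the Moy-Prasad filtration. Each step is a semilinear equation of the following kind.

\subsection{Semilinear Equations}\label{tower}

Let $E$ and $Q$ be finite-dimensional vector spaces over a perfect field containing $k$. Let $\alpha:E\to Q$ be a linear surjection and $\beta:E\to Q$ a $q$-semilinear surjection. Call $(\alpha,\beta)$ \emph{degenerate} if there are subspaces $E_1\subset E$ and $Q_1\subset Q$, of the same positive codimension, with $\alpha(E_1)+\beta(E_1)\subset Q_1$.

\begin{lemma}\label{pencil}
If $(\alpha,\beta)$ is not degenerate, then for every $c\in Q$ the perfect scheme defined by $\alpha(e)-\beta(e)=c$ is an affine space.
\end{lemma}

\begin{proof}
We use induction on $\dim E$, the case $E=0$ being trivial. If $E\neq0$, then $E_0=\ker\alpha$ is nonzero, since otherwise we could take $E_1=0$ and $Q_1=0$. The induced pair of maps $E/E_0\to Q/\beta(E_0)$ is not degenerate, so its solutions form an affine space. Split $E\to E/E_0$ linearly. The lifts of a solution $\bar e$ are the vectors $\bar e+e_0$ with $\beta(e_0)=\alpha(\bar e)-\beta(\bar e)-c$, and the right side lies in $\beta(E_0)$. On perfect schemes, $\beta:E_0\to\beta(E_0)$ has an additive section. So the solution scheme is the product of the previous one with the vector space $E_0\cap\ker\beta$.
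\end{proof}

We will test degeneracy at a special point. Let $w=v\varphi\in\varphi W_I$, so that $v\in W_{\varphi(I)}$. By Lang's theorem there is $g\in\cP$ with $g^{-1}\varphi(g)=\dot v$. The point
\begin{equation}\label{special}
y_w=gt^\lambda \quad\text{satisfies}\quad \varphi(y_w)=gt^{\varphi\lambda},
\end{equation}
so it lies in $X_\lambda$.

\begin{proof}[Proof of Proposition \ref{fibration}]
Write $\lambda'=\varphi\lambda$. Let $0<d_1<d_2<\cdots$ be the positive jumps of the Moy-Prasad filtration at $x$, and let $\cP_i$ be the subgroup of depth $d_i$. Then $\fg_i=\cP_i/\cP_{i+1}$ is a vector group, on which $\cP$ acts linearly and $\varphi$ acts $q$-semilinearly. Put
$$O_i=\cP/\cP^\lambda\cP_i,\qquad O_i'=\cP/\cP^{\lambda'}\cP_i,\qquad D_i=\cP/(\cP^\lambda\cap\cP^{\lambda'})\cP_i.$$
The decomposition into root groups gives $\cP^\lambda\cP_i\cap\cP^{\lambda'}\cP_i=(\cP^\lambda\cap\cP^{\lambda'})\cP_i$, so $D_i\subset O_i\times O_i'$. Define
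$$X_i=\{y\in O_i \ | \ (y,\varphi y)\in D_i\}.$$
Then $X_1=Y_I$. By Lemma \ref{pairs}, $X_i=X_\lambda$ for large $i$.

The group $\fg_i$ acts transitively on the fibers of $O_{i+1}\to O_i$, of $O'_{i+1}\to O'_i$, and of $D_{i+1}\to D_i$. Let $\fs_y\subset\fg_i$ be the linear subspace fixing the points above $y$. Once we choose an origin in the fiber of $O_{i+1}$ over $y\in X_i$, the fiber of $X_{i+1}$ is given by an equation $\alpha(e)-\beta(e)=c$. Here
$$\alpha,\beta:\ E=\fg_i/\fs_y\longrightarrow Q=\fg_i/(\fs_y+\fs_{\varphi y})$$
are induced by the identity and by $\varphi$. The spaces $E$ and $Q$ form vector bundles on $X_i$, and origins exist Zariski locally. Since $\alpha$ is surjective, $X_{i+1}\to X_i$ is locally the perfection of a smooth surjection of relative dimension $\dim E-\dim Q$. Adding these dimensions, $X_\lambda$ has pure dimension $\dim D_i-\dim O_i'$ for large $i$.

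There are $2\delta$ affine roots $a$ with $a(\lambda)=0$ and $a(\lambda')=-1$. Those with $a(x)\geq0$ number $\dim D_i-\dim O_i$. Replacing $a$ by $-a-1$ shows that those with $a(x)\leq-1$ number $\dim D_i-\dim O_i'$. The others number $n(\lambda)$. As $\dim O_i=\dim O_i'$, the dimension formula follows.

Now let $\lambda$ be tight, and choose an elliptic $w\in\varphi W_I$. We claim that $(\alpha,\beta)$ is not degenerate at the image of $y_w$ in $X_i$. After conjugating by $g$, the space $E$ has a basis $e_a$ indexed by the affine roots with $a(x)=d_i$ and $a(\lambda)<0$. Note that $\lambda'=w\lambda$. If $a(w\lambda)\geq0$, then $\alpha(e_a)=0$. Otherwise $a\circ w$ is also an index, and $\alpha(e_a)$ is a multiple of $\beta(e_{a\circ w})$.

Suppose that $(E_1,Q_1)$ exhibits degeneracy. Then $\alpha$ induces a bijection $E/E_1\to Q/Q_1$, so $E_1=\alpha^{-1}(Q_1)$. The average of the points $w^j\lambda$ is fixed by $w$, so it equals $x$. Since $a(x)>0$, there is a least $j\geq1$ with $a(w^j\lambda)\geq0$. Induction on this $j$ gives $e_a\in E_1$ for every $a$. So $E_1=E$, a contradiction.

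Finally, assume inductively that $X_i$ is irreducible. Degeneracy is a closed condition, because Grassmannians are proper. So the claim and Lemma \ref{pencil} show that the generic fiber of $X_{i+1}\to X_i$ is an affine space. This map is open, so $X_{i+1}$ is irreducible.
\end{proof}

\subsection{Irreducible Components}

The second part of the next proposition is due to Xiao and Zhu \cite{XZ}. We include a proof, since we will need it in equal characteristic.

\begin{proposition}\label{components}
Let $Z$ be an irreducible component of $X$.
\begin{enumerate}
\item After translating $Z$ by $J$, its stabilizer is $\cP^\varphi$ for a very special vertex $x$, and $Z=Z_\lambda$ for a unique tight $\lambda$.
\item If $b=1$ and $x=0$, then $X$ has pure dimension $\delta$, and $\lambda\mapsto Z_\lambda$ is a bijection from the tight elements of $\Lambda$ to the $J$-orbits of components.
\end{enumerate}
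\end{proposition}

\begin{proof}
Let $F$ be $p$-adic. Then $X$ is equidimensional \cite{Tak}, and the stabilizer of a top-dimensional component is a very special parahoric subgroup \cite[Theorem A]{HZZ}. The generic point of $Z$ lies in a unique $X_\lambda$. The connected component of $Y_{I(\lambda)}$ containing its image is stable under $\bG(\F_q)$. So $Y_{I(\lambda)}$ is connected and $\lambda$ is tight. Now (1) follows from Proposition \ref{fibration}.

For (2), let $F$ be arbitrary. Among the $J$-translates of $Z$, choose one whose generic point lies in $X_\lambda$ with $\langle 2\rho,\lambda\rangle$ minimal. Suppose that $\lambda$ is not tight. Then $\lambda-\omega$ is dominant, where $\omega$ is the sum of some $\sigma$-orbit of fundamental coweights. So there are $\cP$-equivariant maps from $\cP t^\lambda$ and $\cP t^{\sigma\lambda}$ to $\cP t^\omega$, preserving base points. By Lemma \ref{pairs}, a point $y\in X_\lambda$ and its conjugate $\sigma y$ have the same image. This image lies in the finite set $G(\mathcal{O}_F)t^\omega$, so it is a constant $g_0t^\omega$ on $Z\cap X_\lambda$. The generic point of $(g_0t^\omega)^{-1}Z$ then lies in $X_{\lambda-\omega}$, a contradiction.

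Thus every component is a translate of some $Z_\lambda$. Both $\lambda$ and $\sigma\lambda$ are dominant, so $n(\lambda)=0$. Hence all the $Z_\lambda$ have dimension $\delta$, and all are components. The stabilizer of $Z_\lambda$ is bounded and contains $G(\mathcal{O}_F)$, so it equals $G(\mathcal{O}_F)$. This group is its own normalizer, so distinct $\lambda$ give distinct orbits.
\end{proof}

Taking $I=I(\lambda)$, we have proved Theorem A(1).

\section{From Deligne-Lusztig Varieties to Elliptic Classes}

Our next objective is to extract a conjugacy class from $I$, and to recognize this class in the birational geometry of $Z$. Throughout this section, $\lambda$ is tight, $I=I(\lambda)$, and $Z=Z_\lambda$.

\subsection{The Type}

Give $\bW\varphi$ the length function $l$ and the Bruhat order of $\bW$, and let $\mathrm{DL}(w)$ be the Deligne-Lusztig variety of $w\in\bW\varphi$. A \emph{move} replaces $w$ by $sws$, where $s$ is a simple reflection and $l(sws)\leq l(w)$. We use three facts from \cite{GP,He07,HN}.
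\begin{itemize}
\item Every element can be moved, in several steps, to one of minimal length in its class.
\item An element of minimal length in its class is elliptic, unless it lies in $W_{I'}\varphi$ for a proper $\varphi$-stable set $I'$ of simple reflections.
\item Any two elements of minimal length in an elliptic class are joined by moves.
\end{itemize}
Let $\cT(w)$ be the set of classes that contain an element $w'\leq w$. For elliptic classes, $\fc\preceq\fc'$ means that $\fc\in\cT(w)$ for one, or equivalently every, element $w$ of minimal length in $\fc'$. This is a partial order \cite[\S1.2]{AHN}.

\begin{proposition}\label{type}
There is a unique elliptic class $\type(Z)$ such that an elliptic class $\fc$ meets $\varphi W_I$ if and only if $\fc\preceq\type(Z)$. The variety $Y_I$ is stably birational to $\mathrm{DL}(w)$ for every $w$ of minimal length in $\type(Z)$.
\end{proposition}

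\begin{proof}
Suppose that $w=sw'>w'$, and let $w''$ be the larger of $w'$ and $w's$. The elements below $w$ are the $u$ and $su$ with $u\leq w'$. The elements below $w''$ are the $u$ and $us$ with $u\leq w'$. Hence $\cT(w)=\cT(w'')$. Moreover, by the proof of \cite[Theorem 1.6]{DL}, $\mathrm{DL}(w)$ is isomorphic to $\mathrm{DL}(w'')$ if $w''=w's$, and is birational to $\mathrm{DL}(w'')\times\A^1$ if $w''=w'$.

A nontrivial move that preserves length is a replacement of the first kind, or the inverse of one. If $w$ admits a move that lowers length, then it admits a replacement of the second kind. So from any $w$ we can reach an element of minimal length in its own class, without changing $\cT(w)$ or the stable birational class of $\mathrm{DL}(w)$.

Apply this to the longest element $w$ of $W_I\varphi W_I$. The elements below $w$ are exactly those of $W_I\varphi W_I$. So $\cT(w)$ consists of the classes meeting $\varphi W_I$, and $\mathrm{DL}(w)$ is dense in the preimage of $Y_I$ in the full flag variety. This preimage is a Zariski locally trivial flag bundle over $Y_I$. As $\cT(w)$ contains the Coxeter class, the element we reach is elliptic. Its class has the required properties, and it is unique because $\preceq$ is a partial order.
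\end{proof}

This proves Theorem A(2).

\subsection{Fixed Points of Tori}

\begin{lemma}\label{fixed}
Let $S\subset T_\fc(\F_q)$ be a subgroup on which no root of $\bG$ is trivial. If $S$ has a fixed point on $Y_I$, then $\fc$ meets $\varphi W_I$.
\end{lemma}

\begin{proof}
The order of $S$ is prime to $p$, and the $S$-invariants in $\mathrm{Lie}(\bG)$ are $\mathrm{Lie}(T_\fc)$. So every $T_\fc$-orbit in $(\bG/P_I)^S$ is open. It is then closed as well, hence proper, hence a point. Thus the given point is $gP_I$, with $g$ conjugating the standard torus to $T_\fc$. The element $g^{-1}\varphi(g)$ normalizes the standard torus and lies in $P_IP_{\varphi(I)}$. So $\fc$ meets $W_I\varphi W_I$, and hence $\varphi W_I$.
\end{proof}

\begin{proof}[Proof of Theorem A(3)]
Put $S=T_\fc(\F_q)$. A root $\gamma$ is trivial on $S$ only if $\gamma=(q\theta-1)\chi$, where $\chi$ lies in the root lattice of $G$ and $\theta$ is an automorphism of its root system. Give the short roots length $1$. Then $|\gamma|\leq\sqrt3$, while $|(q\theta-1)\chi|\geq(q-1)|\chi|\geq2$. So no root is trivial on $S$. The closure of the graph of $X_\lambda\to Y_I$ is a proper model of $Z$ mapping to $Y_I$. If it has an $S$-fixed point, then $\fc\preceq\type(Z)$ by Lemma \ref{fixed}.

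For the converse we adapt the argument of Koll\'ar and Szab\'o \cite[Appendix]{RY}. Choose $w\in\fc\cap\varphi W_I$, and let $g$ and $y_w$ be as in \eqref{special}. The prime-to-$p$ torsion of $(gT(\mathcal{O}_L)g^{-1})^\varphi$ is a lift of $S$, and it fixes $y_w$.

We claim that $X_\lambda$ contains a chain of irreducible, normal, $S$-stable, locally closed subvarieties, one of each dimension, ending in $y_w$. At a fixed point of a smooth variety, such a chain is cut out by local parameters that are eigenvectors for $S$. This applies to $Y_I$. It also applies to the fiber of $X_{i+1}\to X_i$ over the image of $y_w$, which is the perfection of the smooth variety $\{\alpha(e)=\beta(e)\}$ in a linear representation of $S$. Now pull back a chain from $X_i$ to $X_{i+1}$, take the connected components through the image of $y_w$, and continue with a chain in this fiber. The claim follows by induction.

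An equivariant rational map from one member of the chain to a proper variety is defined at the generic point of the next member, by normality. Restricting repeatedly, we obtain an $S$-fixed point on any proper model of $Z$.
\end{proof}

\section{Counting Components with the Dual Group}\label{count}

In this section we prove Theorem B. Take $b=1$ and $x=0$, and write $V=V_\mu$. By Propositions \ref{components} and \ref{type}, $N_\fc$ is the cardinality of
$$\Lambda_\fc=\{\lambda\in X_* \text{ dominant} \ | \ \sigma\lambda-\lambda\in W\mu \text{ and } \fc \text{ meets } \sigma W_{I(\lambda)}\}.$$
(Such a $\lambda$ is tight, because $\fc$ is elliptic.) In particular, $N_\fc$ does not depend on the field $F$. We will use this freedom to choose $q$.

\subsection{The Upper Bound}

\begin{proposition}\label{upper}
For every elliptic class $\fc$, we have $N_\fc\leq\dim V^{H_\fc}$.
\end{proposition}

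\begin{proof}
Fix $w\in\fc$ and a lift $\dot w\in N(\widehat T)\sigma$ with centralizer $H_\fc$. Let $\lambda\in\Lambda_\fc$. Since $V$ is minuscule, there is a nonzero $\hG$-map $\Phi:V_\lambda\otimes V\to V_{\sigma\lambda}$. The element $\dot w$ gives an $H_\fc$-equivariant isomorphism $V_\lambda\to V_{\sigma\lambda}$, taking the weight $\eta$ to $w\eta$. So
$$f_\lambda(a)=\Tr\big(v\mapsto\dot w^{-1}\Phi(v\otimes a)\ \big|\ V_\lambda\big)$$
is an $H_\fc$-invariant linear form on $V$. As $H_\fc$ is reductive, it suffices to show that the $f_\lambda$ are linearly independent.

Let $e_\nu\in V$ be a nonzero vector of weight $\nu$. Since $w-1$ is invertible, only the weight $\eta=(w-1)^{-1}\nu$ contributes to $f_\lambda(e_\nu)$. So $f_\lambda(e_\nu)=0$ unless $\eta$ is a weight of $V_\lambda$.

We claim that $f_\lambda(e_\nu)\neq0$ if $\eta\in W\lambda$. In this case the $\eta$-weight space is a line, spanned by $v_\eta$, and we must show that $\Phi(v_\eta\otimes e_\nu)\neq0$. One element of $W$ makes both $\eta$ and $\eta+\nu$ dominant. So for this assertion we may assume that $\eta=\lambda$ and $\nu=\sigma\lambda-\lambda$. The subspace $v_\lambda\otimes V$ generates $V_\lambda\otimes V$ under the lowering operators. Hence $\Phi(v_\lambda\otimes V)$ contains the highest weight vector of $V_{\sigma\lambda}$, which proves the claim.

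By Lemma \ref{pairs}(2), each $\lambda\in\Lambda_\fc$ has a $W$-conjugate $\eta$ for which $\nu(\lambda)=w\eta-\eta$ lies in $W\mu$. The matrix $\big(f_\lambda(e_{\nu(\lambda')})\big)$ is then triangular for the dominance order, with nonzero diagonal.
\end{proof}

\subsection{Satake Cycles}\label{satake}

It remains to prove the following.

\begin{proposition}\label{lower}
If $\fc$ is elliptic and regular, then $N_\fc\geq\dim V^{H_\fc}$.
\end{proposition}

The proof takes three lemmas. Both sides are multiplicative in products of groups, and both equal $1$ if $\mu=0$. So assume that $G$ is $F$-simple and $\mu\neq0$. The sum of the minuscule representations of $\hG$ is then faithful and self-dual. Hence every irreducible representation is a summand of a tensor product of minuscule ones.

Fix a root of unity $\zeta$ that is the eigenvalue of a regular eigenvector for $\fc$. Complex conjugation shows that $\zeta^{-1}$ has the same property.

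From now until the end of Section \ref{modl} we use ordinary schemes. Let $\Gr$ be the power series affine Grassmannian of the split form of $G$ over $\Z$, and let $\tau$ be the pinned automorphism that acts as $\sigma$ on $X_*$. For a sequence $\eta=(\eta_1,\dots,\eta_m)$ of dominant minuscule coweights, put
$$M(\eta)=\{(y_1,\dots,y_m)\in\Gr^m \ | \ \inv(y_{i-1},y_i)=\eta_i\},$$
where $y_0$ is the base point. This is smooth, projective and cellular over $\Z$. Write
$$M=M(\eta),\qquad M'=M(\tau\eta),\qquad \widetilde M=M(\eta,\mu).$$
Each maps to $\Gr$ by its last coordinate. A \emph{Satake cycle} is an irreducible component $\Sigma$ of $\widetilde M\times_{\Gr}M'$ over $\overline{\Q}$ of dimension $\dim M+\delta$.

The space of pairs in relative position $\mu$ carries a torsor under the Levi subgroup defined by $\mu$, equivariant for the loop group. A \emph{characteristic class} is an integral polynomial $a$, homogeneous of degree $\delta$, in the Chern classes of the associated vector bundles. We evaluate $a$ on $\widetilde M$ using the last two coordinates. The restrictions $\bar a$ of these classes to the flag variety $M(\mu)$ span $H^{2\delta}(M(\mu),\C)$.

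We recall what is needed from the geometric Satake equivalence over $\C$; see \cite{MV}, \cite[\S5]{Zhu2} and \cite[\S4]{FKK}.
\begin{itemize}
\item We have $H^*(M)=V_{\eta_1}\otimes\dots\otimes V_{\eta_m}$. Up to a shift, the grading is given by the cocharacter $2\rho$ of $\hG$. An ample class on $\Gr$ acts as a principal nilpotent element $e$.
\item The identification $H^*(\widetilde M)=H^*(M)\otimes V$ takes $\xi\cdot a$ to $\xi\otimes\bar a$. This is the description of the tensor structure by equivariant cohomology.
\item The maps $\Sigma_*:H^*(\widetilde M)\to H^*(M')$ given by Satake cycles form a basis of the $\hG$-equivariant maps.
\item The isomorphism $\tau^*:H^*(M')\to H^*(M)$ intertwines the automorphism $\sigma^{-1}$ of $\hG$, for the pinning given by a $\tau$-invariant $e$.
\end{itemize}
For a Satake cycle $\Sigma$ and a characteristic class $a$, define
$$R_{\Sigma,a}(z)=\sum_i z^i\,\Tr\big(\xi\mapsto\tau^*\Sigma_*(\xi\cdot a)\ \big|\ H^{2i}(M,\Z)\big)\ \in\ \Z[z].$$

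\begin{lemma}\label{rank}
As $\eta$, $\Sigma$ and $a$ vary, the matrix $\big(R_{\Sigma,a}(\zeta)\big)$ has rank $\dim V^{H_\fc}$.
\end{lemma}

\begin{proof}
Put $\theta=2\rho(\zeta^{1/2})\sigma^{-1}\in\hG\sigma^{-1}$, and let $H$ be its centralizer in $\hG$. Each $\Sigma$ defines a map
$$\hG\sigma^{-1}\to V^*,\qquad g\sigma^{-1}\mapsto\big(v\mapsto\Tr(g\,\tau^*\Sigma_*(\,\cdot\otimes v))\big),$$
which is equivariant for conjugation. Up to a nonzero factor depending only on $M$, its value at $\theta$ takes $\bar a$ to $R_{\Sigma,a}(\zeta)$. By the Peter-Weyl theorem, these maps span all equivariant morphisms $\hG\sigma^{-1}\to V^*$. The element $\theta$ has finite order, so its conjugacy class is closed. Their values at $\theta$ therefore span $(V^*)^H$. As $H$ contains the image of $2\rho$, an $H$-invariant form is determined by its restriction to $H^{2\delta}(M(\mu))$. So the rank is $\dim V^H$.

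We finish by showing that $\theta^{-1}$ is conjugate to a lift of $\fc$. This is a standard argument; compare \cite{Pan,RLYG}. Complete $e$ to a $\sigma$-fixed principal triple $(e,2\rho,f)$. The map $\zeta\,\mathrm{Ad}(\theta^{-1})$ preserves the Kostant slice $e+\widehat{\fg}^f$. Take $w\in\fc$ and a regular $v\in\mathrm{Lie}(\widehat T)$ with $wv=\zeta^{-1}v$. Let $v'$ be the unique point of the slice that is conjugate to $v$. Then $\zeta\,\mathrm{Ad}(\theta^{-1})v'$ is conjugate to $\zeta wv=v$, so it equals $v'$. Conjugating $v'$ to $v$ thus carries $\theta^{-1}$ to an element of $N(\widehat T)\sigma$ taking $v$ to $wv$. Since $v$ is regular, this element lifts $w$.
\end{proof}

\subsection{Characteristic Numbers Modulo $\ell$}\label{modl}

Let $q$ be a prime, and take $F=\F_q((t))$. Then $\sigma$ acts on $\Gr_k$ as the composite of $\tau$ and the $q$-power Frobenius morphism. We evaluate characteristic classes on the reduced scheme $X$ using the pair $(y,\sigma y)$. The bundles are $J$-equivariant, so the integer $\int_Z a$ depends only on the $J$-orbit of the component $Z$.

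\begin{lemma}\label{lefschetz}
For each Satake cycle $\Sigma$ there are integers $n_{\Sigma,\lambda}$, indexed by the tight $\lambda$, such that for all $a$,
$$R_{\Sigma,a}(q)=\sum_\lambda n_{\Sigma,\lambda}\int_{Z_\lambda}a.$$
\end{lemma}

\begin{proof}
Specialize $\Sigma$ to a cycle on $\widetilde M\times_{\Gr}M'$ over $k$. For our cellular varieties, specialization identifies the Chow rings over $k$ with the cohomology rings over $\C$, compatibly with correspondences \cite[\S20.3]{Ful}. In codimension $i$ we have $\sigma^*=q^i\tau^*$. By the Lefschetz formula, $R_{\Sigma,a}(q)$ is the intersection number in $M\times M'$ of the pushforward of $a\cap[\Sigma]$ with the graph $\Gamma:M\to M\times M'$ of $\sigma$.

Refined Gysin maps commute with proper pushforward and with Chern classes \cite[\S6.2--6.3]{Ful}. So this number is the degree of $a\cap\Gamma^![\Sigma]$. Now $\Gamma^![\Sigma]$ is a cycle class of dimension $\delta$ on the proper scheme of points $(y_1,\dots,y_m,y)\in\widetilde M$ with $y=\sigma y_m$. Projection to $y_m$ maps the underlying reduced scheme to $X$, compatibly with characteristic classes. Since $X$ has pure dimension $\delta$, the pushforward of $\Gamma^![\Sigma]$ is an integral combination of components. The lemma follows from Proposition \ref{components}(2).
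\end{proof}

\begin{lemma}\label{divisible}
Let $\ell$ be a sufficiently large prime, and let $\mathfrak{l}$ be a prime of $\Z[\zeta]$ with residue field $\F_\ell$. Suppose that $q\equiv\zeta \pmod{\mathfrak{l}}$. If $\lambda$ is tight and $\lambda\notin\Lambda_\fc$, then $\ell$ divides $\int_{Z_\lambda}a$ for every $a$.
\end{lemma}

\begin{proof}
Frobenius acts on the $\ell$-torsion $X_*\otimes\mu_\ell(k)$ of $T_\fc$ as $qw$, with $w\in\fc$. Choose, independently of $\ell$, a regular vector in $X_*\otimes\Z[\zeta]$ on which $w$ acts by $\zeta^{-1}$. For large $\ell$, its reduction modulo $\mathfrak{l}$ is still regular. It generates a subgroup $S\subset T_\fc(\F_q)$ of order $\ell$ on which no root is trivial.

By Lemma \ref{fixed}, $S$ acts freely on $Y_{I(\lambda)}$. We have $S\subset G(\F_q)\subset J$, so $S$ also acts freely on the closure $Z'\subset Z_\lambda\times Y_{I(\lambda)}$ of the graph of $X_\lambda\to Y_{I(\lambda)}$. This is a projective variety mapping birationally onto $Z_\lambda$. The vector bundles defining $a$ are $S$-equivariant, so they descend to $Z'/S$, and
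$$\int_{Z_\lambda}a=\int_{Z'}a=\ell\int_{Z'/S}a.$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $d=\dim V^{H_\fc}$. By Lemma \ref{rank}, the matrix $\big(R_{\Sigma,a}(\zeta)\big)$ has a nonzero minor of size $d$. Choose a large prime $\ell$ that splits completely in $\Z[\zeta]$, and a prime $\mathfrak{l}$ above it not dividing this minor. By Dirichlet's theorem there is a prime $q\equiv\zeta\pmod{\mathfrak{l}}$. Then $\big(R_{\Sigma,a}(q)\big)$ has rank at least $d$ modulo $\ell$. By Lemmas \ref{lefschetz} and \ref{divisible}, its rows modulo $\ell$ lie in the span of the vectors $\big(\int_{Z_\lambda}a\big)_a$ with $\lambda\in\Lambda_\fc$. Hence $N_\fc\geq d$.
\end{proof}

Propositions \ref{upper} and \ref{lower} together prove Theorem B.

\subsection{Restrictions of Scalars of Unitary Groups}

Let $G$ be the restriction of scalars of an unramified $\mathrm{PU}_n$ along the unramified extension of degree $f$, and keep the assumption $b=1$. Classes in $W\sigma$ correspond to classes for $\mathrm{PU}_n$ by taking $f$-th powers, and $V=\bigotimes_{i=1}^f\bigwedge^{r_i}\C^n$. The elliptic classes are indexed by the partitions of $n$ into odd parts. If $n=md$ with $d$ odd, then the class $(d^m)$ is regular. Its group $H_\fc$ is the stabilizer in $\mathrm{SL}_n$ of the bilinear form given by a permutation matrix of that cycle type. So Theorem B reads
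$$N_{(d^m)}=\dim\Big(\bigotimes_{i=1}^f\bigwedge\nolimits^{r_i}\C^n\Big)^{\SO_m\times\GL_m^{(d-1)/2}}.$$
For $n=3$ there are two elliptic classes. The variety of $(3)$ is open in the Fermat curve of degree $q^f+1$, and the variety of $(1^3)$ is open in the flag variety. This gives the example in the introduction.

\section{The $\GU(r,s)$ Rapoport-Zink Space}

We will now list the components, and compute their types, when $F=\Q_p$ and $G$ is the adjoint group of $\GU(r,s)$. Here $n=r+s\geq3$ and $\mu=(1^r,0^s)$.

\subsection{Split Primes}\label{split}

In this case $G=\mathrm{PGL}_n$ and $J=\mathrm{PGL}_e(D)$, where $e=\gcd(r,s)$ and $D$ is a division algebra of degree $n/e$. The group $\bW$ is a product of $n/e$ copies of $S_e$, which $\varphi$ permutes cyclically. The only elliptic class is the Coxeter class. Its variety is the complement in $\mathbb{P}^{e-1}$ of the hyperplanes defined over $\F_{p^{n/e}}$. For $r=s=2$ this is a projective line with $p^2+1$ points removed, in agreement with \cite{Fox}.

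\subsection{Inert Primes}

If $rs$ is even, then $b=1$. We take $x=0$, so that $\bW=S_n$. If $rs$ is odd, then $J$ is not quasi-split. Its very special parahoric subgroups are all conjugate to the stabilizer of an almost self-dual lattice. We take $x$ accordingly, so that $\bW=S_{n-1}$. In both cases $\bW=S_N$, and $\cP^\varphi$ is its own normalizer in $J$.

Use coordinates $\eta\in\R^n/\R(1,\dots,1)$ with origin $x$. Put $i^*=N+1-i$ for $i\leq N$, and put $n^*=n$ if $N<n$. Then $(\varphi\eta)_i=-\eta_{i^*}$, and $C$ is given by $\eta_1\geq\dots\geq\eta_N$. A point lies in $X_*$ when $\eta_i-\eta_j\in\Z$ for $i,j\leq N$ and, if $N<n$, also $\eta_n-\eta_1\in\frac12+\Z$.

An element $\lambda\in\Lambda$ has a unique representative $\eta\in\R^n$ for which the numbers
$$\nu_i=\eta_i+\eta_{i^*}$$
consist of $r$ zeros and $s$ ones. We attach to $\lambda$ the palindrome $\nu=\nu_1\cdots\nu_N$.

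\begin{proposition}\label{words}
The map $Z_\lambda\mapsto\nu$ is a bijection from the $J$-orbits of irreducible components of $X$ to the admissible words, and $Y_{I(\lambda)}=Y_\nu$.
\end{proposition}

\begin{proof}
Put $a_i=\eta_i-\eta_{i+1}$ for $i<N$. Then $a_i-a_{N-i}=\nu_i-\nu_{i+1}$. Tightness says that $\min(a_i,a_{N-i})=0$ for all $i$, which is equivalent to
$$a_i=\max(0,\nu_i-\nu_{i+1}).$$
So every palindrome arises from exactly one such sequence $\eta_1,\dots,\eta_N$. Its middle value is $\epsilon/2$, where $\epsilon$ is the middle letter. The formula for $a_i$ also identifies $Y_{I(\lambda)}$ with $Y_\nu$. If $rs$ is even, we are done by Proposition \ref{components}(2).

If $rs$ is odd, the lattice condition forces $\nu_n=1-\epsilon$. Since $\varphi\eta=\eta-\nu$, the number $n(\lambda)$ counts the $i\leq N$ with $\nu_i=\epsilon$ and $\eta_i=\epsilon/2$. These are the positions of the middle run, so $\dim Z_\lambda=(rs-c_0)/2$. Admissible words exist and $X$ is equidimensional. By Proposition \ref{components}(1), the components are therefore the translates of the $Z_\lambda$ with $c_0=1$. They lie in distinct orbits because $\cP^\varphi$ is its own normalizer.
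\end{proof}

The elements of $\bW\varphi$ are the maps $-\pi$ with $\pi\in S_N$, and $-\pi$ is elliptic exactly when all cycles of $\pi$ have odd length. By Adams, He and Nie \cite{AHN}, the order $\preceq$ is the reverse of the dominance order on these cycle types.

\begin{proposition}\label{partition}
The type of the component with word $\nu$ has $c_0$ parts and satisfies \eqref{formula}.
\end{proposition}

\begin{proof}
By Lemma \ref{pairs}(2), a cycle type meets $\varphi W_I$ exactly when it contains a permutation $\pi$ with $\eta_i+\eta_{\pi(i)}\in\{0,1\}$ for all $i\leq N$. Join two elements of $\epsilon/2+\Z$ when their sum is $0$ or $1$. The resulting graph is a half-line with a loop at its endpoint $\epsilon/2$. Number its other edges $1,2,\dots$ from that end. The cycles of $\pi$ are then closed walks, which together visit each value as often as it occurs among $\eta_1,\dots,\eta_N$.

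These multiplicities determine how often each edge is used. We can read off the numbers from the permutation $i\mapsto i^*$: the loop is used $c_0$ times, and there are $c_j$ round trips along edge $j$. So a partition $(n_i)$ into odd parts is $\preceq\type(Z)$ exactly when these steps can be divided into closed walks of lengths $n_i$. Call such a partition \emph{feasible}. The type is feasible and is dominated by every feasible partition. For each $h\geq0$ it therefore maximizes
$$K_h=\sum_i\min(n_i,2h+1).$$
Let $m(h)$ be the right side of \eqref{formula}, with $m(0)=0$. We must show that the maximum of $K_h$ is $c_0+2m(h)$.

Every closed walk of odd length uses the loop. So there are at most $c_0$ walks, and $K_h\leq(2h+1)c_0$. Now let $j<h$. At most $c_{j+1}$ walks use edge $j+1$. Each of these takes at least $2j+1$ steps on the loop and the first $j$ edges, and the other walks take all their steps there. Hence
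$$K_h\leq c_0+2(c_1+\dots+c_j)+2(h-j)c_{j+1}.$$
This proves that $K_h\leq c_0+2m(h)$.

To attain the bound, put $e_j=\min(c_0,\dots,c_j)$ and build walks numbered $1,\dots,c_0$. Give walk $i$ one loop, and one round trip along each edge $j$ with $i\leq e_j$. Each remaining round trip along edge $j$ may be added to any walk $i\leq e_j$. Add them one at a time. Give each to the eligible walk of largest index that has fewer than $h$ round trips so far, or to walk $1$ if there is none.

Let $u\geq0$ be maximal such that walks $1,\dots,u$ all end with at least $h$ round trips. If $u=c_0$, then $K_h=(2h+1)c_0$. Otherwise, let $j$ be maximal with $e_j>u$. Walk $u+1$ has fewer than $h$ round trips, so $j<h$. Also $c_{j+1}=e_{j+1}\leq u$. Walk $u+1$ was always available for the edges up to $j$, so the first $u$ walks make exactly one round trip along each of these edges. The other walks use only these edges, and have at most $h$ round trips each. Thus
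$$\tfrac12(K_h-c_0)=(c_1+\dots+c_j-uj)+uh\geq c_1+\dots+c_j+(h-j)c_{j+1}\geq m(h).$$
\end{proof}

\subsection{Examples}\label{examples}

If $c_0\geq c_1\geq\cdots$, then \eqref{formula} says that exactly $c_j$ parts are at least $2j+1$. So every partition of $n$ into odd parts is a type for some signature. If $rs$ is odd, then $c_0=1$ and every component has Coxeter type.

For $\GU(2,n-2)$, put the two zeros in positions $i$ and $n+1-i$. If $i<n/2$, the runs are $(c_0,c_1,c_2)=(n-2i,1,i-1)$ and the type is $(2i+1,1^{n-2i-1})$. If $i=n/2$, the type consists of two odd parts that are as nearly equal as possible. Thus the $\lfloor n/2\rfloor$ orbits described in \cite{FI,FHI} all have different types.

For $\GU(2,6)$ the types are $(3,1^5)$, $(5,1^3)$, $(7,1)$ and $(5,3)$. The class $\fc=(5,3)$ is not regular, and $N_\fc=3$. Here $H_\fc$ is a maximal torus of $\SO_8$, so $\dim V^{H_\fc}=4$. Regularity therefore cannot be dropped from the equality in Theorem B.

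\section{The $\GU(r,s)$ Shimura Variety}

It remains to pass from the Rapoport-Zink space $\mathcal{N}$ to the supersingular locus. The uniformization theorem \cite[Theorem 6.30]{RZ} gives an isomorphism
$$\mathcal{M}_K^{ss}\cong\bigsqcup_i\Gamma_i\backslash\mathcal{N}_{red}$$
for finitely many discrete subgroups $\Gamma_i$ of the group of self-quasi-isogenies of the basepoint. For $K^p$ sufficiently small, the $\Gamma_i$ are torsion-free and the quotient maps are local isomorphisms.

\begin{proof}[Proof of Theorem C]
The stabilizer in $\Gamma_i$ of an irreducible component of $\mathcal{N}_{red}$ is discrete and compact, so it is trivial. Hence each component of $\mathcal{N}_{red}$ maps birationally onto a component of $\mathcal{M}_K^{ss}$, and every component arises in this way. After perfection, the components of $\mathcal{N}_{red}$ are components of $X$, and they represent all $J$-orbits because $J$ permutes the connected components of $X$ transitively \cite{CKV}. The theorem now follows from Theorem A, Propositions \ref{words} and \ref{partition}, and the first paragraph of Section \ref{examples}.
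\end{proof}

\end{document}
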